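\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\HH{\mathbb{H}}\def\ZZ{\mathbb{Z}}
\def\I{\mathcal{I}}\def\E{\mathcal{E}}\def\EG{\underline{E}\Gamma}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Map}{Map}
\title{The range of the Stolz index map for Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
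Let $G$ be a Hausdorff Lie groupoid. We show that every index of a twisted Dirac operator on a proper cocompact $G$-manifold with finite stabilizers is also the index of the untwisted Dirac operator on a free cocompact $G$-manifold whose boundary has positive scalar curvature. It follows that, for all countable groups and all foliated bundles, the Bott-stable range of the Stolz index map contains the image of the Baum--Connes assembly map, integrally. This proves the surjectivity part of Stolz's conjecture for every group with surjective assembly map, and solves a realization problem of Zenobi for the Dirac operator. For groups satisfying the Bost conjecture, the range is exactly the image of the assembly map.
\end{abstract}

\section*{Introduction}

A metric of positive scalar curvature (psc) on the boundary of a compact spin manifold gives the Dirac operator a higher index. Stolz \cite{St1,RS} organised such manifolds into bordism groups $R_n(\Gamma)$. He conjectured that the index map $R_n(\Gamma)\to KO_n(C^*_r\Gamma)$ becomes bijective after inverting a Bott manifold $B$, that is, a closed simply connected spin $8$-manifold with $\widehat A(B)=1$. Piazza and Schick \cite{PS} and Xie and Yu \cite{XY} extended the index map to a morphism from Stolz's exact sequence to the analytic surgery sequence.

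Zenobi \cite{Z} constructed this morphism for a Lie groupoid $G$ whose classifying space is a manifold, by means of wrong-way maps and a delocalized APS theorem for the adiabatic groupoid $G^\circ_{ad}$. To produce metrics with different $\varrho$-classes from it, one has to know which classes are indices. This is left open in \cite[\S4]{Z}, already for the projection $p_\gamma$ given by a torsion element of the group of a foliated bundle.

The present paper is about this question. With no assumption on the classifying space, we consider the \emph{stable range}
\[
\I_n(G)=\bigcup_{k}\im\big(\Ind_G\colon R_{n+8k}(G)\to KO_n(C^*G)\big),\qquad n\in\ZZ/8 .
\]
All C*-algebras are real, and $C^*$ is either the full or the reduced completion.

\subsubsection*{Lie groupoids}

A closed $G$-family is a proper cocompact $G$-manifold without boundary whose anchor map is a submersion, see Definition \ref{family}.

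\begin{main}\label{A}
Let $G$ be a Hausdorff Lie groupoid, $P$ a closed spin $G$-family of dimension $n$ with finite stabilizers, and $\xi\in KO^j_G(P)$. Then the index $\Ind_G(P,\xi)$ of the Dirac operator twisted by $\xi$ lies in $\I_{n-j}(G)$.
\end{main}

The statement is false for infinite stabilizers, see Remark \ref{circle}.

\subsubsection*{Groups and foliated bundles}

\begin{main}\label{B}
Let a countable group $\Gamma$ act smoothly on a closed manifold $T$, and let $\mu$ be the real Baum--Connes assembly map with coefficients in $C(T)$.
\begin{enumerate}
\item $\im\mu\subset\I_*(T\rtimes\Gamma)$. In particular, the index map is stably onto whenever $\mu$ is onto.
\item If $T$ is a point, then
\[
\im\mu\ \subset\ \I_*(\Gamma)\ \subset\ \im\big(KO_*(\ell^1\Gamma)\to KO_*(C^*\Gamma)\big).
\]
Both inclusions are equalities if the real Bost assembly map $KO^\Gamma_*(\EG)\to KO_*(\ell^1\Gamma)$ is onto.
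\end{enumerate}
\end{main}

When $\Gamma$ is finitely presented and satisfies the Baum--Connes conjecture, we deduce that every element of the analytic structure group is a $\varrho$-class (Corollary \ref{rho}). Zenobi's problem is solved in Section \ref{fol}.

\subsubsection*{Earlier work}

For torsion-free groups and $T$ a point, the first inclusion is classical \cite{RS}. Ebert and Randal-Williams \cite{ERW} proved a version of it for the higher homotopy groups of spaces of psc metrics, again without torsion. For groups with torsion, the work of Botvinnik--Gilkey \cite{BG}, Weinberger--Yu \cite{WY} and B\'arcenas--Zeidler \cite{BZ} led to the theorem of Xie, Yu and Zeidler \cite{XYZ}, which is the closest to ours. They prove the first inclusion of Theorem \ref{B}(2), and the surjectivity of $\varrho$, \emph{rationally}. Our statements are integral, and they apply to groupoids.

Xie, Yu and Zeidler also ask whether an index can lie outside $\im\mu$. Wang, Xie and Yu \cite{WXY} lift the index to $\ell^1\Gamma$ when the scalar curvature of the boundary is sufficiently large. We follow their strategy and remove the largeness assumption by using heat kernel domination \cite{HSU}. For other $\ell^1$-consequences of positive scalar curvature see \cite{M2}. The related problem of deciding which closed spin manifolds stably carry a psc metric is solved in \cite{St2,M1}.

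\subsubsection*{The method}

We first exchange the stabilizers of $P$ for the action of a single auxiliary finite group $A$. This is a K-theoretic analogue of the covering constructions used for algebraic stacks, see for instance \cite{KV}. Next, following Conner and Floyd \cite{CF}, we reduce to the case where $\xi$ is an Euler class. Finally, we realize Thom classes of representations of $A$ by families of metrics on closed \emph{free} $A$-manifolds. This last step combines Atiyah's power operations \cite{At} with the idea, taken from \cite{WY,XYZ}, of removing a psc neighbourhood of a fixed point set.

\subsubsection*{What remains open}

One would like to have $\I_*(\Gamma)=\im\mu$ for every group. We prove this only when either $\mu$ or the Bost map is onto, and the reduced $\mu$ is not always onto by \cite{OAI}. For a general Lie groupoid we do not know which part of the Baum--Connes image comes from closed families. Unlike \cite{XYZ}, we give no bound on the dimension. We do not treat the injectivity of the index map or the signature operator.

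\section{Groupoids and the Stolz index map}

\subsection{Families and cycles}

Let $G\rightrightarrows X$ be a Hausdorff Lie groupoid.

\begin{definition}\label{family}
A \emph{$G$-family} is a manifold $P$, possibly with boundary, with a smooth proper $G$-action such that the anchor map $P\to X$ and its restriction to $\partial P$ are submersions. Dimension, metrics, scalar curvature and spin structures refer to the fibres of the anchor map, and all structures are $G$-invariant. We call $P$ \emph{closed} if $P/G$ is compact and $\partial P=\emptyset$.

A \emph{$G$-cycle} is a spin $G$-family with free action and compact quotient, together with a psc metric on its boundary.
\end{definition}

For a cycle $P$, the principal bundle $P\to W=P/G$ is a transverse $1$-cocycle as in the appendix of \cite{Z}, with pull-back groupoid $(P\times_XP)/G$. A transverse map $W\to X$ corresponds to $P=G\times_XW$. We define $R_n(G)$ from the $n$-dimensional cycles by the bordism relation of \cite[\S3.5]{Z}, using cocycles in place of maps to $BG$. For a discrete group this is Stolz's group.

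\subsection{Index classes}

Degrees in K-theory are read modulo $8$. Signs that depend only on dimensions and conventions will not matter, and we write them as $\pm$.

Let $Y$ be an $n$-dimensional Riemannian spin $G$-family without boundary. Assume that $Y$ is complete, in the sense that some invariant function with cocompact sublevel sets has bounded gradient. The Clifford-linear Dirac operator $D_Y$ is then regular and self-adjoint on the Hilbert $C^*G$-module $\E(Y)$ obtained by completing the compactly supported spinors.

Suppose that $\scal\ge4c>0$ outside a cocompact set. Let $\chi$ be an odd continuous function equal to $1$ on $[\sqrt c,\infty)$. By the Lichnerowicz formula $\chi(D_Y)^2-1$ is compact, so $\chi(D_Y)$ defines a class $\Ind_G(Y)\in KO_n(C^*G)$. If $P$ is cocompact with psc boundary, we define $\Ind_G(P)$ by attaching a half-cylinder. After complexification and suspension this is the index of \cite[\S3.5]{Z}.

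We put $KO^j_G(Y)=KO_{-j}(C_0(Y)\rtimes G)$, so that supports are always cocompact. With no assumption on the curvature, $D_Y$ defines a class in $KKO_n(C_0(Y)\rtimes G,C^*G)$, and we set
\[
\Ind_G(Y,\xi)=\xi\otimes[D_Y]\in KO_{n-j}(C^*G),\qquad \xi\in KO^j_G(Y).
\]
We use the following standard properties, see \cite{Bu,CS,Ka,Z}.

\begin{itemize}
\item[(I1)] $\Ind_G(Y)$ is constant along deformations of the metric for which the above hypotheses hold uniformly. It vanishes if the scalar curvature is uniformly positive. It is additive under gluing along psc boundaries, and it descends to $R_n(G)$.
\item[(I2)] The product with $B$ induces Bott periodicity on indices. Hence $\I_n(G)$ is an increasing union of subgroups.
\item[(I3)] Let $P$ be a closed spin family. Let $\pi\colon P'\to P$ be an equivariant spin vector bundle, or an equivariant bundle of closed spin manifolds with compact structure group. Then $\Ind_G(P',\xi')=\pm\Ind_G(P,\pi_!\xi')$.
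\item[(I4)] Let $A$ be a finite group and let $\varepsilon\colon C^*(G\times A)\to C^*G$ be the augmentation. On modules, $\varepsilon_*$ takes $A$-invariants. Hence $\varepsilon_*\Ind_{G\times A}(P)=\Ind_G(P/A)$ for a $(G\times A)$-cycle $P$. If instead $P$ is a closed spin $G$-family with trivial $A$-action and $y\in RO(A)$, then
\[
\varepsilon_*\Ind_{G\times A}(P,\xi y)=\dim(y^A)\,\Ind_G(P,\xi).
\]
\end{itemize}

We also need the following consequence of the surgery theorem, see \cite[Theorem 1.1]{St1}, \cite{RS} and \cite[\S4]{XYZ}.

\begin{theorem}[Stolz]\label{stolz}
Let $N$ be a closed connected spin manifold of dimension $n-1\ge5$, with fundamental group $\Gamma$ and a psc metric $g_0$. Every element of $R_n(\Gamma)$ is represented by $(\widetilde N\times[0,1],\,g_0\sqcup g_1)$ for some psc metric $g_1$ on $N$.
\end{theorem}

\subsection{Equivariant KO-theory}\label{KO}

Let $P$ be a closed $G$-family with finite stabilizers. Then $P\rtimes G$ presents a compact orbifold. By a theorem of Pardon \cite[Corollary 1.3]{Pa}, every compact orbifold is the quotient of a closed manifold by a smooth action of some $U(r)$. This has two consequences.
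\begin{itemize}
\item There is an equivariant vector bundle on $P$ which is \emph{faithful}, meaning that each stabilizer acts faithfully on its fibre. Tensoring with $\HH$, we can take it quaternionic.
\item $KO^*_G(P)$ is the equivariant KO-theory of a compact Lie group acting on a closed manifold. So products, Thom isomorphisms and Gysin sequences are available \cite{Se}, and $KO^4_G(P)$ is the Grothendieck group of equivariant quaternionic bundles.
\end{itemize}

We write $\tau_E$ for the Thom class of a spin vector bundle $E$, and $e(E)$ for its restriction to the zero section. A quaternionic bundle of rank $k$ is spin, through $Sp(k)\to Spin(4k)$. For a compact Lie group $K$, the group $KO^{4k}_K(\mathrm{pt})$ is $RO(K)$ or $RSp(K)$, so its elements are determined by their complex characters. For a quaternionic representation $E$, the character of $e(E)$ is $\det_\CC(1-g|E)$.

\section{Families of metrics}

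Throughout this section $A$ is a finite group and $U$ is an orthogonal representation of $A$.

\begin{definition}
An \emph{$A$-model over $U$} is a closed spin $A$-manifold $Q$ with a smooth family of metrics $(h_u)_{u\in U}$ such that each $a\in A$ is an isometry from $h_u$ to $h_{au}$, and $h_u$ has psc for large $|u|$. Its Dirac operators have a family index
\[
\ind(h)\in KO_A^{-\dim Q}(U).
\]
The model is \emph{proper} if $\min\scal(h_u)\to\infty$ as $|u|\to\infty$. A \emph{Thom model} is a proper model such that $U$ is a spin representation, $8$ divides $\dim U$ and $\dim Q$, and $\ind(h)=\tau_U$.
\end{definition}

Without changing the index, we can make a model proper, by multiplying $h_u$ by a positive function of $|u|$ that decays fast enough. Alternatively, a radial reparametrization makes $h_u$ psc and constant along rays for $|u|\ge\frac12$. A product of proper models, with the product metrics, is a proper model over the direct sum of the representations. Its index is the exterior product of the indices.

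\subsection{An index formula}

Let $P$ be a closed spin $(G\times A)$-family and let $F\to P$ be an equivariant Euclidean spin vector bundle, with disc bundle $D(F)$ and sphere bundle $S(F)$. Let $\phi\colon F\to U$ be a smooth $G$-invariant and $A$-equivariant map which is a linear isometric embedding on each fibre.

\begin{proposition}\label{formula}
For every $A$-model $(Q,h)$ over $U$ there is a psc metric on $S(F)\times Q$ for which
\[
\Ind_{G\times A}\big(D(F)\times Q\big)=\pm\Ind_{G\times A}\big(F,\phi^*\ind(h)\big).
\]
If $P$ is a point, $F=U=\RR$, and $h_u$ is locally constant for $|u|\ge\frac12$, this metric is $h_{-1}\sqcup h_1$.
\end{proposition}

\begin{proof}
Arrange that $h_u$ is psc and constant along rays for $|u|\ge\frac12$. Choose a metric $b$ on the family $F$ which is a product on $\{|v|\ge\frac12\}=S(F)\times[\frac12,\infty)$. Choose a smooth function $f\colon[0,\infty)\to(0,1]$ with $f=1$ on $[0,2]$ and $f(r)=e^{-r}$ for $r\ge3$. On $F\times Q$ consider the complete metrics
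\[
g_t=\lambda^2b+k_t,\qquad k_t=f(|v|)^{2t}\,h_{\phi(v)},\qquad t\in[0,1].
\]
The projection to $F$ is a Riemannian submersion with integrable horizontal distribution. Therefore
\[
\scal(g_t)=f^{-2t}\scal(h_{\phi(v)})+\lambda^{-2}\kappa_t,
\]
where $\kappa_t$ is a universal expression in $\scal(b)$, $k_t^{-1}\nabla k_t$ and $k_t^{-1}\nabla^2k_t$, the derivatives being taken along $(F,b)$. The function $f$ enters $\kappa_t$ only through derivatives of $\log f$, so $\kappa_t$ is uniformly bounded. Fix $\lambda$ so large that all $g_t$ have uniformly positive scalar curvature on $\{|v|\ge\frac12\}$.

The metric $g_0$ is a product on this set. It therefore induces a psc metric on $S(F)\times Q$, and by (I1) the index of $D(F)\times Q$ is that of the Dirac operator $D$ of $g_1$. The operator $D$ has compact resolvent, because $\scal(g_1)\to\infty$.

Since the horizontal distribution is integrable, $D=D^v+D^h$. Here $D^v$ is the family of Dirac operators along $Q$, and $D^h$ is the Dirac operator of $F$ coupled to the bundle of $L^2$-spinors along $Q$ with its unitary connection. Regarded as an operator on a Hilbert module over $C_0(F)\rtimes(G\times A)$, the family $D^v$ has compact resolvent and represents $\phi^*\ind(h)$.

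By Kucerovsky's criterion \cite{Ku}, $D$ represents $[D^v]\otimes[D_F]$ if the following three conditions hold:
\begin{enumerate}
\item[(i)] $D$ is a $D_F$-connection;
\item[(ii)] $\operatorname{Dom}D\subset\operatorname{Dom}D^v$;
\item[(iii)] $\langle Ds,D^vs\rangle+\langle D^vs,Ds\rangle\ge-c_1\langle s,s\rangle$ for some constant $c_1$.
\end{enumerate}
Condition (i) is the Leibniz rule, applied to smooth compactly supported vertical spinors. For the other two, note that $R=D^vD^h+D^hD^v$ differentiates only along $Q$, and to first order. On the end we have $D^v=f^{-1}D_{h_{\phi(v)}}$, where $D_{h_{\phi(v)}}$ runs through a compact family of invertible elliptic operators and $f'/f$ is bounded. Hence $R(1+(D^v)^2)^{-1/2}$ is bounded, and so
\[
\langle Rs,s\rangle\ge-\tfrac12\langle D^vs,D^vs\rangle-c_1\langle s,s\rangle
\]
for smooth compactly supported $s$. These sections form a core. Now (ii) follows from $D^2=(D^v)^2+(D^h)^2+R$, and (iii) follows from $DD^v+D^vD=2(D^v)^2+R$.
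\end{proof}

\subsection{Tensor powers}

Let $C\subset A$ be a subgroup of index $m$ and let $Q$ be a $C$-space. The space $\Map_C(A,Q)\cong Q^m$ of left $C$-equivariant maps carries the $A$-action $(a\varphi)(a')=\varphi(a'a)$. This action factors through the wreath product $C\wr\Sigma_m$.

\begin{lemma}\label{norm}
Let $Q$ be a Thom model for $C$ over $U$, where $U=0$ is allowed. With the product metrics and suitable spin structures, $Q'=\Map_C(A,Q)$ is a Thom model for $A$ over $U'=\Map_C(A,U)$.
\end{lemma}

\begin{proof}
In ranks divisible by $8$, an equivariant spin structure is the same as an equivariant bundle of irreducible graded real Clifford modules. Let $C\wr\Sigma_m$ act on graded $m$-th tensor powers with the Koszul signs. Applied to the spinor bundles, this gives equivariant spin structures on $Q'$ and $U'$.

The group $KO^0_C(U)$ is the set of homotopy classes of pairs $(\mathcal H,D)$, where $\mathcal H$ is a graded equivariant Hilbert $C_0(U)$-module and $D$ is an odd invariant regular self-adjoint operator with compact resolvent. Indeed, a Kasparov cycle or homotopy can be taken with an invariant self-adjoint contraction $\mathsf F$, and then $\mathsf F(1-\mathsf F^2)^{-1/2}$ is such an operator on the closure of $(1-\mathsf F^2)\mathcal H$.

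The exterior power
\[
\Big(\mathcal H^{\widehat\otimes m},\ \sum_{i=1}^m1\widehat\otimes\cdots\widehat\otimes D\widehat\otimes\cdots\widehat\otimes1\Big)
\]
is a pair of the same kind over $U^m$, equivariant for $C\wr\Sigma_m$. The construction can be carried out with a parameter in $[0,1]$, so it preserves homotopies. It sends the Dirac family of $Q$ to that of $Q'$. It also sends Clifford multiplication by $u\in U$, which represents $\tau_U$, to Clifford multiplication by $u'\in U'$. Hence the index of $Q'$ is $\tau_{U'}$.
\end{proof}

\subsection{Free Thom models}

\begin{lemma}\label{prime}
A group $C$ of prime order $p$ has a Thom model $Q_C$ over the trivial representation $\RR^8$ such that $C$ acts freely on $Q_C$.
\end{lemma}

\begin{proof}
The Bott manifold is a Thom model for the trivial group over $0$. By Lemma \ref{norm}, the manifold $B^p$ with the cyclic action has index $1\in RO(C)$.

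The action is free outside the diagonal, which has codimension $8(p-1)\ge3$. An invariant tubular neighbourhood of the diagonal is a disc bundle. Choose an invariant connection and put a small torpedo metric on the discs. This gives the neighbourhood an invariant psc metric which is a product near the boundary. By (I1), the complement is a $C$-cycle of dimension $8p$ and index $1$.

Let $C\subset Sp(1)$ act on $S^{8p-1}\subset\HH^{2p}$. The quotient is a spin manifold with psc. Theorem \ref{stolz} gives invariant psc metrics $h_{-1}$ and $h_1$ on $S^{8p-1}$ such that the cylinder between them has index $1$. Join them by a path $(h_u)_{u\in\RR}$ of invariant metrics, locally constant for $|u|\ge\frac12$. Proposition \ref{formula}, with $G$ trivial and $P$ a point, shows that the inverse Thom isomorphism sends $\ind(h)$ to $\pm1$. Thus $\ind(h)=\pm\tau_\RR$. Make this model proper, take the product of eight copies, and orient $\RR^8$ suitably.
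\end{proof}

\begin{proposition}\label{thom}
Every representation $U_0$ of a finite group $A$ is contained in a representation $U$ over which there is a Thom model $Q$ with free $A$-action.
\end{proposition}

\begin{proof}
For each subgroup $C\subset A$ of prime order, $\Map_C(A,Q_C)$ is a Thom model for $A$ by Lemmas \ref{norm} and \ref{prime}. Evaluation at $1\in A$ is a $C$-equivariant map to $Q_C$, so $C$ acts freely on it. Forgetting the action on $Q_{\ZZ/2}$ and applying Lemma \ref{norm} to the trivial subgroup, we also get a Thom model over $\RR[A]^8$.

Let $Q$ be the product of all the $\Map_C(A,Q_C)$ with enough copies of the last model to ensure $U_0\subset U$. No subgroup of prime order fixes a point of $Q$, so the action is free.
\end{proof}

\section{The realization theorem}

\subsection{Quaternionic projective bundles}

\begin{lemma}\label{HP}
Let $E$ be an equivariant quaternionic bundle of rank $k\ge1$ over a closed family $P$ with finite stabilizers. Let $L$ be the tautological line bundle on $\pi\colon\HH P(E)\to P$. Then
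\[
\pi_!\big(e(L)^{k-1}\big)=\pm1,\qquad \pi_!\big(e(L)^k\big)=\pm\big([E]-k[\HH]\big).
\]
\end{lemma}

\begin{proof}
The fibre $\HH P^{k-1}$ is a spin $Sp(k)$-manifold. It suffices to prove the two formulas in $KO^0_{Sp(k)}(\mathrm{pt})$ and $KO^4_{Sp(k)}(\mathrm{pt})$, hence for characters on the maximal torus. Let $t_1,\dots,t_k$ be its coordinates and put $u_i=2-t_i-t_i^{-1}$.

At the $i$-th fixed point, $e(L)$ restricts to $u_i$. The tangent weights there are $t_jt_i^{\pm1}$ for $j\ne i$, so the tangent space has Euler class $\pm\prod_{j\neq i}(u_i-u_j)$. The sign does not depend on $i$, because permutation matrices preserve the orientation. By the fixed point formula,
\[
\pi_!\big(e(L)^l\big)=\pm\sum_{i=1}^k\frac{u_i^l}{\prod_{j\ne i}(u_i-u_j)} .
\]
The sum equals $1$ for $l=k-1$. For $l=k$ it equals $\sum_iu_i$, which is the character of $k[\HH]-[E]$.
\end{proof}

\subsection{Removing the stabilizers}

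\begin{proposition}\label{free}
Let $P$ and $\xi$ be as in Theorem \ref{A}. There are a finite group $A$, a closed spin $(G\times A)$-family $P'$ on which $G$ acts freely, and a class $\xi'\in KO^*_{G\times A}(P')$ such that
\[
\Ind_G(P,\xi)=\varepsilon_*\Ind_{G\times A}(P',\xi').
\]
\end{proposition}

\begin{proof}
Take a faithful quaternionic bundle $E$ of rank $r$ on $P$. By Lemma \ref{HP} and (I3), we can replace $(P,\xi)$ by $(\HH P(E),\pm e(L)^{r-1}\pi^*\xi)$ without changing the index. After repeating this, we may assume that $E=L_1\oplus\dots\oplus L_r$ is a sum of quaternionic line bundles.

By compactness the orders of the stabilizers are bounded. Let $d$ be an even common multiple of them. The virtual character $z=2-t^d-t^{-d}$ of $Sp(1)$ has only even weights, so it is real. The associated class $z(L_j)\in KO^0_G(P)$ restricts to zero on every orbit, since $t^d=1$ on the stabilizers. It therefore vanishes on an invariant neighbourhood of every orbit. Finitely many such neighbourhoods cover $P$, so there is an $m\geq1$ with
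\begin{equation}\label{nil}
z(L_j)^m=0\qquad(1\le j\le r).
\end{equation}

Let $\RR^d$ be the permutation representation of $\Sigma_d$, and put
\[
y_0=\sum_i(-1)^i\Lambda^i(\RR^d/\RR)\in RO(\Sigma_d).
\]
Its character $\det(1-a\,|\,\RR^d/\RR)$ equals $d$ on the $(d-1)!$ cycles of length $d$, and vanishes elsewhere. Thus $\dim y_0^{\Sigma_d}=1$. Moreover
\begin{equation}\label{adams}
y_0\cdot e(\HH\otimes\RR^d)=y_0\cdot z\quad\text{in }RO(Sp(1)\times\Sigma_d).
\end{equation}
Indeed, the Euler class has degree $4d\equiv0$. Both characters vanish at $(t,a)$ unless $a$ is a $d$-cycle, and in that case the Euler class has the value
\[
\prod_{\zeta^d=1}(1-t\zeta)(1-t^{-1}\zeta)=(1-t^d)(1-t^{-d})=z(t).
\]

For each $j$ let $A_j=(\Sigma_d)^m$. Put $E_j=L_j\otimes(\RR^d)^{\oplus m}$, where the $i$-th factor of $A_j$ acts on the $i$-th summand. Let $y_j\in RO(A_j)$ be the exterior product of $m$ copies of $y_0$. By \eqref{adams} and \eqref{nil},
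\[
y_j\,e(E_j)=y_j\,z(L_j)^m=0\quad\text{in }KO^0_{G\times A_j}(P).
\]
The Gysin sequence now gives a class $\eta_j\in KO^*_{G\times A_j}(S(E_j))$ whose push-forward to $P$ is $y_j$.

Set $A=\prod_jA_j$, and let $\pi\colon P'\to P$ be the fibre product of the $S(E_j)$. Then $\pi_!(\eta_1\cdots\eta_r)=\pm y$, where $y=y_1\cdots y_r$ satisfies $\dim y^A=1$. By (I3) and (I4), the required formula holds for $\xi'=\pm\pi^*\xi\cdot\eta_1\cdots\eta_r$.

Finally, an element of $G$ that fixes a point of $P'$ fixes a non-zero vector in the fibre of each $L_j$. It then acts trivially on each of these quaternionic lines. Since $E$ is faithful, it is a unit.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

By Proposition \ref{free}, it is enough to show that $\varepsilon_*\Ind_{G\times A}(P,\xi)\in\I_*(G)$ when $P$ is a closed spin $(G\times A)$-family on which $G$ acts freely. In this case $P/G$ is a closed $A$-manifold and $KO^*_{G\times A}(P)=KO^*_A(P/G)$.

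\emph{Reduction to an Euler class.} Let $j$ be the degree of $\xi$, and choose $l\ge1$ with $j+l\equiv4$. Let $\beta\in KO^l(S^l)$ be the Thom class of $\RR^l\subset S^l$, whose push-forward to the point is $1$. By (I3), the pairs $(P,\xi)$ and $(P\times S^l,\xi\times\beta)$ have the same index up to sign.

Write $\xi\times\beta=[E']-[E'']$ with $E'$ and $E''$ quaternionic. This class vanishes on $P\times\{\infty\}$ and $S^l$ is connected, so the two bundles have the same rank at every point. After adding trivial bundles over invariant open and closed subsets, this rank is a constant $k\geq1$. Then
\[
\xi\times\beta=\big([E']-k[\HH]\big)-\big([E'']-k[\HH]\big).
\]
By Lemma \ref{HP}, each bracket is, up to sign, the push-forward of $e(L^{\oplus k})$ from a projective bundle, on which $G$ still acts freely. Since $\I_*(G)$ is a group, we may assume that $\xi=e(E)$ for an equivariant quaternionic bundle $E$ on $P$.

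\emph{Realization of an Euler class.} The bundle $E$ descends to the closed $A$-manifold $P/G$. It therefore embeds equivariantly and isometrically in $P\times U_0$ for some representation $U_0$ of $A$. Take $U\supset U_0$ and $(Q,h)$ from Proposition \ref{thom}. Let $F$ be the orthogonal complement of $E$ in $P\times U$, with the spin structure determined by those of $E$ and $U$. Let $\phi\colon F\to U$ be the projection.

The Thom class of $P\times U=E\oplus F$ is $\tau_E\tau_F$. Restricting it to $F$, we obtain
\[
\phi^*\ind(h)=\phi^*\tau_U=e(E)\,\tau_F .
\]
Proposition \ref{formula} and (I3) give a psc metric on $S(F)\times Q$ with
\[
\Ind_{G\times A}\big(D(F)\times Q\big)=\pm\Ind_{G\times A}\big(P,e(E)\big).
\]
The group $A$ acts freely on $Q$, and $G$ acts freely on $D(F)$. Hence $G\times A$ acts freely on $D(F)\times Q$. By (I4), the quotient $(D(F)\times Q)/A$ is a $G$-cycle with index $\pm\varepsilon_*\Ind_{G\times A}(P,e(E))$. \qed

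\begin{remark}\label{circle}
Let $G=S^1$ and let $P$ be a point. Then $\Ind_G(P,1)$ is the trivial representation, and it does not lie in $\I_0(S^1)$.

To see this, take a cycle of dimension $8k$, attach the cylinder, and rescale the orbits by a factor $\delta\in(0,1]$. By O'Neill's formula the scalar curvature does not decrease. On invariant spinors the Dirac operator is unitarily equivalent to $D_0+\delta Z$, where $Z$ is bounded and $D_0$ is the horizontal Dirac operator \cite{Am}. The spectral gap on the cylinder is uniform in $\delta$, so $D_0$ is Fredholm with the same index. This index is zero, because $D_0$ anticommutes with Clifford multiplication by the unit vector along the orbits. So the trivial representation has multiplicity zero in the index of every such cycle.
\end{remark}

\section{Discrete groups}

\subsection{The image of the assembly map}

The following lemma is of a standard kind, compare \cite{BOSW} and \cite[\S7.1]{M1}.

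\begin{lemma}\label{thick}
Every cocompact proper $\Gamma$-CW complex $Y$ maps equivariantly to a closed spin $\Gamma$-family $Z$.
\end{lemma}

\begin{proof}
By \cite[Corollary 2.7]{LO}, $Y$ carries a faithful equivariant Hermitian bundle, of rank $r$ say. The group $\Gamma$ acts freely on its frame bundle $\mathrm{Fr}$, and $\mathrm{Fr}/\Gamma$ is a finite $U(r)$-CW complex. Such a complex is an equivariant retract of a compact smooth $U(r)$-manifold \cite{BOSW}. By doubling, it is a retract of a closed one, say $M$.

Pull back the covering $\mathrm{Fr}\to\mathrm{Fr}/\Gamma$ to a covering $\widehat M\to M$. There are $(\Gamma\times U(r))$-equivariant maps $\mathrm{Fr}\to\widehat M\to\mathrm{Fr}$, so $U(r)$ acts freely on $\widehat M$. Hence $Z_0=\widehat M/U(r)$ is a closed $\Gamma$-family, and $Y$ maps to it. The sphere bundle $Z=S(TZ_0^{\oplus3}\oplus\RR)$ has an equivariant section. It is spin, because its tangent bundle is stably the pull-back of $TZ_0\otimes\HH$.
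\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
The domain of $\mu$ is the colimit of the groups $KKO^\Gamma_*(C_0(Y),C(T))$ over the cocompact subcomplexes $Y\subset\EG$. By the universal property of $\EG$, the inclusion of $Y$ factors up to equivariant homotopy through the manifold $Z$ of Lemma \ref{thick}. Thus every class comes from $KKO^\Gamma_*(C_0(Z),C(T))$ for some $Z$.

Kasparov's Poincar\'e duality \cite[\S4]{Ka}, combined with the Green--Julg theorem for proper cocompact actions \cite{KS}, states that the cap product with $[D_Z]$ is an isomorphism
\[
KO_\Gamma^{\dim Z-n}(Z\times T)\longrightarrow KKO^\Gamma_n\big(C_0(Z),C(T)\big).
\]
The assembly map sends $\xi\cap[D_Z]$ to $\Ind_{T\rtimes\Gamma}(Z\times T,\xi)$. Since $Z\times T$ is a closed spin $(T\rtimes\Gamma)$-family with finite stabilizers, Theorem \ref{A} applies.
\end{proof}

\subsection{An upper bound for the range}

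The map $\mu$ is the Bost map followed by $KO_*(\ell^1\Gamma)\to KO_*(C^*\Gamma)$. Hence the next proposition completes the proof of Theorem \ref{B}.

\begin{proposition}\label{l1}
The index of every $n$-dimensional $\Gamma$-cycle $P$ lies in the image of $KO_n(\ell^1\Gamma)$.
\end{proposition}

\begin{proof}
By (I2) we may assume $n\geq1$. Let $\scal\ge4c>0$ on $\partial P$. Put $Y=P\cup\partial P\times[0,\infty)$ and $Y'=\partial P\times\RR$, with Dirac operators $D$ and $D'$. Choose a relatively compact fundamental domain $\Phi\subset\partial P$ and one for the interior of $P$. Extending along the cylinders gives fundamental domains for $Y$ and $Y'$.

Then $\E(Y)=H\otimes C^*\Gamma$, where $H$ is the space of $L^2$-spinors on the fundamental domain. Let
\[
\mathcal A=\ell^1\big(\Gamma,\mathcal K(H)\big)\ \subset\ \mathcal B=\ell^1\big(\Gamma,\mathcal L(H)\big),
\]
where all operators are Clifford-linear. These graded Banach algebras act on $\E(Y)$, the first one by compact operators. An element of $\mathcal B$ which acts as a compact operator has compact coefficients, so it lies in $\mathcal A$. Define $\mathcal B'$ in the same way for $Y'$.

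\emph{Step 1.} Let $\psi$ be a bounded continuous function whose Fourier transform has Gaussian decay away from the origin. We claim that $\psi(D)\in\mathcal B$ and $\psi(D')\in\mathcal B'$. Write $\psi=\sum_{k\geq1}\psi_k$, with $\widehat\psi_k$ supported in $[-k,k]$ and $\|\psi_k\|_\infty=O(e^{-\delta k^2})$ for some $\delta>0$. The operator $\psi_k(D)$ has propagation at most $k$. Collapsing the cylinder is a $1$-Lipschitz map onto the cocompact space $P$, so the number of non-zero coefficients of $\psi_k(D)$ grows at most exponentially in $k$. Each has norm at most $\|\psi_k\|_\infty$. This proves the claim for $D$, and the proof for $D'$ is the same.

\emph{Step 2.} We show that $\|e^{-tD'^2}\|_{\mathcal B'}=O(e^{-ct})$ for $t>1$. The operator $e^{-tD'^2}$ is the tensor product of a contraction on $L^2(\RR)$ with the heat operator of $\nabla^*\nabla+\frac14\scal$ on $\partial P$. By semigroup domination \cite{HSU}, the kernel of the latter is bounded in norm by $e^{-ct}p_t(x,y)$, where $p_t$ is the scalar heat kernel.

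Put $q(v)=\sup_{x\in\Phi}p_{1/2}(x,v)$. The Gaussian upper bound for $p_{1/2}$ and the at most exponential growth of orbits give $c_2:=\sup_v\sum_\gamma q(\gamma v)<\infty$. Since $\int p_{t-1}(v,w)\,dw\le1$, we get
\[
\sum_\gamma\sup_{x,y\in\Phi}p_t(x,\gamma y)\le\iint q(v)\,p_{t-1}(v,w)\sum_\gamma q(\gamma^{-1}w)\,dv\,dw\le c_2^2\operatorname{vol}\Phi .
\]
The norm of an integral operator on $\Phi$ is at most $\operatorname{vol}\Phi$ times the supremum of its kernel, so the estimate follows.

\emph{Step 3.} Let $\psi(x)=\pi^{-1/2}\int_0^2xe^{-tx^2}t^{-1/2}dt$. This is a rescaled error function, and Step 1 applies to it. Let $\chi$ be the function used to define the index. As $D'^2\ge c$, the operator $\chi(D')$ is the sign of $D'$. Hence
\[
K:=(\chi-\psi)(D')=\pi^{-1/2}D'e^{-D'^2}\int_2^\infty e^{-(t-1)D'^2}\,t^{-1/2}\,dt ,
\]
and $K\in\mathcal B'$ by Steps 1 and 2.

Let $\theta$ be the characteristic function of the half-cylinder common to $Y$ and $Y'$. For every $\kappa\in C_0(\RR)$, the operator $\kappa(D)-\theta\kappa(D')\theta$ is compact. Indeed, if $\widehat\kappa$ has compact support, this operator is locally compact and has cocompact support, and the general case follows by density. Taking $\kappa=\chi-\psi$, we find that
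\[
\mathsf F=\psi(D)+\theta K\theta\in\mathcal B
\]
is a compact perturbation of $\chi(D)$. Thus $\mathsf F^2-1$ is compact, and so it lies in $\mathcal A$.

The odd element $\mathsf F$ therefore has square $1$ in $\mathcal B/\mathcal A$. The boundary map for graded real Banach algebras \cite{vD} assigns to it a class in $KO_n(\ell^1(\Gamma,\mathcal K))\cong KO_n(\ell^1\Gamma)$. By naturality, its image in $KO_n(C^*\Gamma)$ is the index of $\mathsf F$, which is $\Ind_\Gamma(P)$.
\end{proof}

\begin{remark}
Lafforgue \cite{La} proved that the complex Bost map is bijective for a class of groups containing all discrete subgroups of reductive Lie groups. For the passage from complex to real assembly maps see \cite{BK}.

The complex statement already shows that the range can be a proper subgroup. For $\Gamma=SL_3(\ZZ)$, the Kazhdan projection has a non-zero class in the complex K-theory of the full C*-algebra, and it maps to zero in the reduced algebra. The reduced assembly map is injective \cite{Ka}, so this class is not in the image of the full assembly map. By Proposition \ref{l1}, it is not the index of any cycle.
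\end{remark}

\subsection{The $\varrho$ classes}

Let $Y$ be a connected CW complex with finitely presented fundamental group $\Gamma$. The real analytic surgery sequence is
\[
KO_{n+1}(C^*_r\Gamma)\xrightarrow{\ \partial\ }S_n^\Gamma(\widetilde Y)\longrightarrow KO_n(Y)\longrightarrow KO_n(C^*_r\Gamma).
\]
When $Y$ is a closed manifold, its complex form is the adiabatic sequence of the fundamental groupoid \cite{Z2}.

A psc metric $g$ on a closed spin manifold $N\to Y$ has a class $\varrho(g)\in S^\Gamma_{\dim N}(\widetilde Y)$ which lifts the fundamental class of $N$. It is unchanged by taking the product with $B$. By the delocalized APS theorem, $\varrho(g_1)-\varrho(g_0)$ is the image under $\partial$ of the index of the cylinder between $g_0$ and $g_1$. For these facts see \cite{XY} and \cite[\S\S1--2]{XYZ}.

\begin{corollary}\label{rho}
If $\mu\colon KO_*^\Gamma(\EG)\to KO_*(C^*_r\Gamma)$ is bijective, then every element of $S_n^\Gamma(\widetilde Y)$ is the $\varrho$-class of a psc metric on a closed connected spin manifold over $Y$, of dimension congruent to $n$ modulo $8$.
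\end{corollary}

\begin{proof}
Let $s\in S^\Gamma_n(\widetilde Y)$. Spin bordism with $B$ inverted maps onto KO-homology \cite{HH}. So the image of $s$ in $KO_n(Y)$ is the class of some $N\to Y$ with $\dim N\geq5$. By surgery we can take $N$ connected, with $\pi_1N\to\Gamma$ bijective.

By exactness, the index of $N$ in $KO_n(C^*_r\Gamma)$ vanishes. When $\mu$ is injective, this implies that $N\times B^k$ has a psc metric $g_0$ for some $k$. This is a theorem of Stolz \cite{St2}; see also \cite[Theorem 1.3 and Appendix D]{M1}. Then $s-\varrho(g_0)=\partial x$ for some $x$. After increasing $k$, Theorems \ref{B} and \ref{stolz} give a psc metric $g_1$ on $N\times B^k$ such that the cylinder between $g_0$ and $g_1$ has index $x$. Hence $\varrho(g_1)=s$.
\end{proof}

\section{Foliated bundles}\label{fol}

Let $M$ be a closed connected manifold whose fundamental group $\Gamma$ acts smoothly on a closed manifold $T$. Let $V=\widetilde M\times_\Gamma T$, with its foliation $\mathcal F$. The monodromy groupoid $G=Mon(V,\mathcal F)$ is Morita equivalent to $T\rtimes\Gamma$, and the equivalence identifies their cycles and indices. By Theorem \ref{B}, every class in the image of the assembly map is the index of a compact foliated manifold whose boundary is transverse to the leaves and has leafwise positive scalar curvature.

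For $\gamma\in\Gamma$ of finite order $m$, let $p_\gamma=\frac1m\sum_{i=1}^m\gamma^i\in C(T)\rtimes\Gamma$. The problem in \cite[\S4]{Z} asks for a cycle with non-empty boundary and index exactly $[p_\gamma]$, whose cocycle comes from a transverse map to $V$. The results of \cite{WY,XYZ} provide a non-zero multiple of this class.

\begin{corollary}
For all large $k$ there are a sphere bundle $V'\to V$, whose pull-back foliation is spin with leaves of dimension $8k-1$, and leafwise psc metrics $(g_j)_{j\in\ZZ}$ on $V'$ such that
\[
\Ind_G\big(V'\times[0,1]\to V,\ g_0\sqcup g_j\big)=j\,[p_\gamma].
\]
If $M$ is spin, the sphere bundle can be taken trivial.
\end{corollary}

\begin{proof}
Let $N$ be the normal sphere bundle of an embedding $M\subset\RR^{8k}$, with $k$ large. If $M$ is spin, we can take instead $N=M\times S^{8k-1-\dim M}$. In both cases $N$ is spin, has fundamental group $\Gamma$, and carries a psc metric $g_0$.

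In $KO_0(C^*\Gamma)$ we have $[p_\gamma]=\Ind_\Gamma(\Gamma/\langle\gamma\rangle,1)$. By Theorem \ref{A} and (I2), this class and all its multiples come from $R_{8k}(\Gamma)$ for large $k$. Theorem \ref{stolz} gives psc metrics $g_j$ on $N$ such that the cylinder between $g_0$ and $g_j$ has index $j[p_\gamma]$.

Lift these metrics to the leaves of $V'=\widetilde N\times_\Gamma T$. The projection $V'\times[0,1]\to V$ is a submersion, hence transverse. The Hilbert module and the Dirac operator of the resulting cycle are obtained from those of $\widetilde N\times[0,1]$ by extension of scalars along $C^*\Gamma\to C(T)\rtimes\Gamma$. This gives the formula.
\end{proof}

Suppose, as in \cite[\S4]{Z}, that $\gamma\ne1$ acts trivially on $T$ and that the traces $\tau_{reg}$ and $\tau_{av}$ are defined by an invariant probability measure. The two traces agree on the image of the adiabatic index, while their values on $p_\gamma$ are $1/m$ and $1$. By the delocalized APS theorem of \cite{Z}, applied with the full completion, the classes $\varrho(g_j)\in K_*(C^*(G^\circ_{ad}))$ are then pairwise distinct.

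\begin{thebibliography}{99}
\small
\bibitem{Am} B.~Ammann, The Dirac operator on collapsing $S^1$-bundles, \emph{S\'emin. Th\'eor. Spectr. G\'eom.} 16 (1998).
\bibitem{At} M.~F. Atiyah, Power operations in K-theory, \emph{Quart. J. Math.} 17 (1966).
\bibitem{BZ} N.~B\'arcenas, R.~Zeidler, Positive scalar curvature and low-degree group homology, \emph{Ann. K-Theory} 3 (2018).
\bibitem{BK} P.~Baum, M.~Karoubi, On the Baum--Connes conjecture in the real case, \emph{Quart. J. Math.} 55 (2004).
\bibitem{BOSW} P.~Baum, H.~Oyono-Oyono, T.~Schick, M.~Walter, Equivariant geometric K-homology for compact Lie group actions, \emph{Abh. Math. Semin. Univ. Hambg.} 80 (2010).
\bibitem{BG} B.~Botvinnik, P.~Gilkey, The eta invariant and metrics of positive scalar curvature, \emph{Math. Ann.} 302 (1995).
\bibitem{Bu} U.~Bunke, A K-theoretic relative index theorem and Callias-type Dirac operators, \emph{Math. Ann.} 303 (1995).
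\bibitem{CF} P.~E. Conner, E.~E. Floyd, \emph{The relation of cobordism to K-theories}, Lecture Notes in Math. 28, Springer, 1966.
\bibitem{CS} A.~Connes, G.~Skandalis, The longitudinal index theorem for foliations, \emph{Publ. RIMS} 20 (1984).
\bibitem{ERW} J.~Ebert, O.~Randal-Williams, Infinite loop spaces and positive scalar curvature in the presence of a fundamental group, \emph{Geom. Topol.} 23 (2019).
\bibitem{HSU} H.~Hess, R.~Schrader, D.~A. Uhlenbrock, Domination of semigroups and generalization of Kato's inequality, \emph{Duke Math. J.} 44 (1977).
\bibitem{HH} M.~Hopkins, M.~Hovey, Spin cobordism determines real K-theory, \emph{Math. Z.} 210 (1992).
\bibitem{Ka} G.~Kasparov, Equivariant KK-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988).
\bibitem{KS} G.~Kasparov, G.~Skandalis, Groups acting properly on ``bolic'' spaces and the Novikov conjecture, \emph{Ann. of Math.} 158 (2003).
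\bibitem{KV} A.~Kresch, A.~Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, \emph{Bull. London Math. Soc.} 36 (2004).
\bibitem{Ku} D.~Kucerovsky, The KK-product of unbounded modules, \emph{K-Theory} 11 (1997).
\bibitem{La} V.~Lafforgue, K-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes, \emph{Invent. Math.} 149 (2002).
\bibitem{LO} W.~L\"uck, B.~Oliver, The completion theorem in K-theory for proper actions of a discrete group, \emph{Topology} 40 (2001).
\bibitem{M2} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu, B.~Zhu, Gromov's simplicial volume vanishing conjecture for positive scalar curvature, arXiv:2606.29135.
\bibitem{M1} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu, B.~Zhu, Positive scalar curvature and higher $\widehat A$-genera, arXiv:2612.11678.
\bibitem{OAI} OpenAI, An irrational-trace counterexample to reduced Baum--Connes, preprint, September 2026.
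\bibitem{Pa} J.~Pardon, Enough vector bundles on orbispaces, \emph{Compos. Math.} 158 (2022).
\bibitem{PS} P.~Piazza, T.~Schick, Rho-classes, index theory and Stolz' positive scalar curvature sequence, \emph{J. Topol.} 7 (2014).
\bibitem{RS} J.~Rosenberg, S.~Stolz, Metrics of positive scalar curvature and connections with surgery, in \emph{Surveys on surgery theory, Vol.~2}, Princeton, 2001.
\bibitem{Se} G.~Segal, Equivariant K-theory, \emph{Publ. Math. IH\'ES} 34 (1968).
\bibitem{St1} S.~Stolz, Concordance classes of positive scalar curvature metrics, preprint, 1998.
\bibitem{St2} S.~Stolz, Manifolds of positive scalar curvature, in \emph{Topology of high-dimensional manifolds}, ICTP Lect. Notes 9, 2002.
\bibitem{vD} A.~Van Daele, K-theory for graded Banach algebras I, \emph{Quart. J. Math.} 39 (1988); II, \emph{Pacific J. Math.} 134 (1988).
\bibitem{WXY} J.~Wang, Z.~Xie, G.~Yu, $\ell^1$-higher index, $\ell^1$-higher rho invariant and cyclic cohomology, preprint, 2022.
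\bibitem{WY} S.~Weinberger, G.~Yu, Finite part of operator K-theory for groups finitely embeddable into Hilbert space and the degree of nonrigidity of manifolds, \emph{Geom. Topol.} 19 (2015).
\bibitem{XY} Z.~Xie, G.~Yu, Positive scalar curvature, higher rho invariants and localization algebras, \emph{Adv. Math.} 262 (2014).
\bibitem{XYZ} Z.~Xie, G.~Yu, R.~Zeidler, On the range of the relative higher index and the higher rho-invariant for positive scalar curvature, \emph{Adv. Math.} 390 (2021); arXiv:1712.03722.
\bibitem{Z} V.~F. Zenobi, Adiabatic groupoid and secondary invariants in K-theory, \emph{Adv. Math.} 347 (2019); arXiv:1609.08015.
\bibitem{Z2} V.~F. Zenobi, The adiabatic groupoid and the Higson--Roe exact sequence, arXiv:1901.05081.
\end{thebibliography}
\end{document}
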